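\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\rank}{\operatorname{rank}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\F}{\mathsf{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\db}{\bar\partial}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
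\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{introremark}{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Non-abelian Hodge Correspondence for Twisted Higgs Bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{14D20, 14H60, 53C07, 53D20}
\keywords{Twisted Higgs Bundles, Meromorphic Connections, Harmonic Metrics, Moduli Spaces, Symplectic Parallel Transport}

\begin{abstract}
Let $D$ be a nonzero effective divisor, possibly non-reduced, on a compact Riemann surface. We construct a non-abelian Hodge correspondence between polystable $K(D)$-twisted Higgs bundles and polystable meromorphic connections with poles bounded by $D$. No condition is imposed on the polar parts, and no parabolic weights appear. The correspondence is an equivalence of tensor categories. In every rank and degree it induces a homeomorphism of moduli spaces, singular points included, which is a symplectomorphism of the stable loci. The proof combines a Kobayashi--Hitchin theorem for smooth metrics with a symplectic parallel transport that commutes with tensor operations. We also show that these categories and spaces depend only on the genus and on $\deg D$.
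\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a compact Riemann surface of genus $g$ with canonical bundle $K$. By the work of Hitchin \cite{Hit}, Donaldson \cite{Don2}, Corlette \cite{Cor} and Simpson \cite{S1,S3}, polystable Higgs bundles of degree zero and semisimple flat bundles on $X$ form equivalent tensor categories. The equivalence induces a homeomorphism of moduli spaces \cite{S5}. These spaces are the fibers over $0$ and $1$ of the moduli space of Deligne's $\lambda$-connections \cite{S6}, and Mochizuki \cite{Moc} proved a Kobayashi--Hitchin theorem for every $\lambda$.

Higgs fields with values in a line bundle $L$ of degree greater than $2g-2$ are also much studied. Their moduli spaces were constructed by Nitsure \cite{Nit}. For $L=K(D)$ they are the Poisson integrable systems of Bottacin \cite{Bot} and Markman \cite{Mar}. The natural de Rham partner is the moduli space of all meromorphic connections with poles bounded by $D$, that is, of connections over the Lie algebroid $T_X(-D)$; see Tortella \cite{Tor}, Langer \cite{Lan} and Ghosh--Paul \cite{GP}. The closest earlier work is that of Alfaya and Oliveira \cite{AO}. For $g\geq2$ and coprime rank and degree, they showed that the two spaces lie in a smooth semiprojective family and have the same motive. It is then natural to ask whether these spaces are related by a non-abelian Hodge correspondence, meaning a tensor equivalence that is a homeomorphism on all moduli spaces. As far as we know, this question has remained open. We answer it affirmatively.

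\begin{introremark}
The tame and wild correspondences of Simpson \cite{S2}, Sabbah \cite{Sab} and Biquard--Boalch \cite{BB} answer a different question. They use metrics that are singular along $D$, and they mix residues with parabolic weights. A Higgs bundle with trivial weights is sent to a connection whose weights vary with the residue of the Higgs field. Moreover, our moduli spaces have dimension $r^2\deg L+1$, which may be odd. So one cannot expect a correspondence that comes from a hyperk\"ahler rotation.
\end{introremark}

The paper proceeds as follows. In Section \ref{sec2} we fix a holomorphic map $s:K\to L$ and consider operators $\nabla:E\to E\otimes L$ with symbol $\lambda s$, which we call twisted $\lambda$-connections. A smooth Hermitian metric $h$ is called \emph{harmonic} if it is a critical point of the sum of Donaldson's functional and $\|\nabla-\lambda s\partial_h\|^2_{L^2}$. This extends Mochizuki's equation to the situation where the symbol has zeros.

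In Section \ref{sec3} we solve this equation and prove that the solutions vary continuously, also at the singular points of the moduli space.

\begin{introtheorem}[Theorem \ref{KH}]
Assume $\deg L>2g-2$. A twisted $\lambda$-connection admits a harmonic metric if and only if it is polystable. The space of solutions modulo unitary gauge transformations is homeomorphic to the algebraic moduli space.
\end{introtheorem}

In the classical theory one harmonic metric serves for a Higgs bundle and for a flat bundle at once. That mechanism is not available when $s$ has zeros. In Section \ref{sec4} we instead move the solutions as $\lambda$ varies, using symplectic parallel transport. Write $\M_{\rm Dol}(X,D,r,d)$ for the moduli space of semistable $K(D)$-twisted Higgs bundles of rank $r$ and degree $d$. Write $\M_{\rm dR}(X,D,r,d)$ for that of semistable connections with poles bounded by $D$.

\begin{introtheorem}[Theorem \ref{cat}, Theorem \ref{mod}]
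Let $D\neq0$ be an effective divisor on $X$. An area form on $X$ and a Hermitian metric on $K(D)$ determine, for every slope, an equivalence between polystable $K(D)$-twisted Higgs bundles and polystable connections with poles bounded by $D$. It has the following properties.
\begin{enumerate}
\item It preserves direct sums, tensor products, duals and underlying smooth bundles.
\item For all $r$ and $d$ it induces a homeomorphism
$$\M_{\rm Dol}(X,D,r,d)\simeq \M_{\rm dR}(X,D,r,d).$$
\item On the stable loci it is a diffeomorphism that identifies the K\"ahler forms.
\end{enumerate}
\end{introtheorem}

Symplectic parallel transport is a classical tool \cite{GLS}; see \cite{HK} for its use in algebraic degenerations. Three facts make it work here. The transport is defined before taking any quotient, on a space that is smooth even at reducible objects. Its generator solves a linear equation that is natural for homomorphisms of Lie algebras. Finally, two monotonicity formulas keep the trajectories from escaping to infinity.

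\begin{introremark}
The correspondence depends on the auxiliary metrics, and we do not claim that it preserves polar parts. The hypothesis $D\neq0$ is used in Proposition \ref{smooth}. Thus our construction complements the classical one and does not contain it.
\end{introremark}

In Section \ref{sec5} we apply the same transport to deformations of $(X,L)$.

\begin{introtheorem}[Theorem \ref{def}, Corollary \ref{confl}]
Fix $g\geq0$ and $n\geq1$. On curves of genus $g$, consider $L$-twisted Higgs bundles with $\deg L=2g-2+n$, and connections with poles bounded by an effective divisor of degree $n$. For all choices of the curve, the line bundle and the divisor, the polystable objects form equivalent tensor categories, and the equivalences induce homeomorphisms of moduli spaces.
\end{introtheorem}

\section{Preliminaries}\label{sec2}

Throughout, $X$ is a compact connected Riemann surface of genus $g\geq 0$, $L$ is a holomorphic line bundle with $\deg L>2g-2$, and $s:K\to L$ is a holomorphic map, possibly zero. We fix a Hermitian metric on $L$ and an area form $\omega$, normalized to have total area $1$. Forms are normed by $|dz|^2\omega=i\,dz\wedge d\bar z$. The symbols $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ denote the $L^2$-product, linear in the first variable, and the $L^2$-norm. For a unitary connection $A$ we put $\F=i\Lambda_\omega F_A$. Then
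\begin{equation}\label{kahler}
\partial_A^*=i\Lambda_\omega\db_A,\quad \db_A^*=-i\Lambda_\omega\partial_A\ \text{ on $1$-forms},\qquad \partial_A^*\partial_A-\db_A^*\db_A=\F\ \text{ on sections}.
\end{equation}

\subsection{Twisted $\lambda$-Connections, Moduli Spaces}

\begin{definition}
Let $\lambda\in\C$. A \emph{twisted $\lambda$-connection} is a holomorphic bundle $E$ with a $\C$-linear map of sheaves $\nabla:E\to E\otimes L$ such that
$$\nabla(fe)=f\nabla e+\lambda\, e\otimes s(df).$$
It is \emph{stable} (resp. \emph{semistable}) if every nonzero proper $\nabla$-invariant subbundle has slope less than (resp. at most) that of $E$. It is \emph{polystable} if it is a direct sum of stable objects of the same slope.
\end{definition}

For $\lambda=0$ these are the $L$-twisted Higgs bundles. For $\lambda=1$ and $s$ the inclusion $K\subset K(D)=L$, they are the meromorphic connections with poles bounded by $D$. Tensor products and duals are defined by the Leibniz rule. We denote by $\cP^\nu_\lambda$ the category of polystable objects of slope $\nu$.

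Fix a rank $r$ and a degree $d$, and put $\nu=d/r$. We use the following known results.

\begin{theorem}\label{known}\
\begin{enumerate}
\item \textup{(\cite[Theorem 4.7]{S4}, see also \cite{Tor,AO})} Semistable twisted $\lambda$-connections of rank $r$ and degree $d$, with $\lambda$ varying, have a quasi-projective moduli space $\M\to\C$. The points of the fiber $\M_\lambda$ are the isomorphism classes of polystable objects. The space $\M$ is a good quotient of a scheme $Q$ parameterizing semistable objects with a basis of $H^0(E(n))$, $n\gg0$. The closed orbits are those of the polystable objects.
\item \textup{(\cite[Theorem 5.5]{Lan}, extending \cite{S7})} A semistable twisted $\lambda$-connection has a Griffiths transverse filtration whose graded Higgs bundle is semistable. Hence, for the action $t\cdot(E,\nabla,\lambda)=(E,t\nabla,t\lambda)$, the limit $\lim_{t\to0}t\cdot p$ exists in $\M_0$ for every $p\in\M$.
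\item \textup{(\cite{AG})} A polystable $L$-twisted Higgs bundle $(E,\varphi)$ admits a Hermitian metric with $\F+[\varphi,\varphi^*]=2\pi\nu$.
\end{enumerate}
\end{theorem}

All moduli spaces carry their classical topology.

\subsection{Configuration Space}

Let $\E$ be a smooth Hermitian bundle of rank $r$ and degree $d$, and let $k\geq2$. Let $\cC$ be the space of triples $x=(A,\varphi,\lambda)$, where $A$ is a unitary connection, $\varphi$ is a section of $\End\E\otimes L$, both of Sobolev class $L^2_k$, and $\lambda\in\C$. We identify $x$ with the triple
$$(\db_A,\nabla,\lambda),\qquad \nabla=\lambda s\partial_A+\varphi .$$
Given a smooth reference connection $A_0$, write $\db_A=\db_{A_0}+a$ and $\nabla=\lambda s\partial_{A_0}+b$. We take $(a,b,\lambda)$ as holomorphic coordinates on $\cC$. Note that
\begin{equation}\label{phi}
\varphi=b+\lambda s(a^*).
\end{equation}
A tangent vector is written $v=(\alpha,\psi,\tau)$, where $\delta\db_A=\alpha$, $\delta\nabla=\tau s\partial_A+\psi$ and $\delta\lambda=\tau$. It is \emph{vertical} if $\tau=0$.

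The twisted $\lambda$-connections form the subset $\cZ\subset\cC$ defined by the holomorphic equation $[\db_A,\nabla]=0$. Viewing $F_A$ as a $(0,1)$-form with values in $\End\E\otimes K$, this equation reads
\begin{equation}\label{hol}
\db_A\varphi+\lambda s(F_A)=0 .
\end{equation}
At $x\in\cZ$ we have the complex
$$\Omega^0(\End\E)\xrightarrow{d_0}\Omega^{0,1}(\End\E)\oplus\Omega^0(\End\E\otimes L)\xrightarrow{d_1}\Omega^{0,1}(\End\E\otimes L),$$
where $d_0u=(\db_Au,[\nabla,u])$ and $d_1(\alpha,\psi)=\db_A\psi-[\nabla,\alpha]$. It is elliptic because $\db_A$ is. The linearization of \eqref{hol} is
\begin{equation}\label{lin}
d_1(\alpha,\psi)+\tau s(F_A)=0 .
\end{equation}
The unitary and complex gauge groups $\cG\subset\cG^\C$, of class $L^2_{k+1}$, act by conjugation on $(\db_A,\nabla)$. An endomorphism $u$ generates the holomorphic vector field $u^\sharp=(-d_0u,0)$.

\begin{proposition}\label{smooth}
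If $x\in\cZ$ is semistable, then $d_1$ is surjective. Hence $\cZ$ is a complex Hilbert manifold near $x$, and $\lambda:\cZ\to\C$ is a submersion there.
\end{proposition}

\begin{proof}
After a complex gauge transformation we may assume that $x$ is smooth. By Serre duality, a functional vanishing on the image of $d_1$ is a holomorphic section $w$ of $\End E\otimes KL^{-1}$. Choose a local coordinate and local holomorphic frames, so that $\nabla=\lambda\sigma\partial_z+B$. Since $w$ annihilates all $[\nabla,\alpha]$, integration by parts gives
$$\lambda\,\partial_z(\sigma w)+[B,w]=0 .$$
The composite $KL^{-1}\xrightarrow{s}\mathcal O_X\xrightarrow{\lambda d}K=KL^{-1}\otimes L$ is a twisted $\lambda$-connection on $KL^{-1}$, and the equation says that $w:E\to E\otimes KL^{-1}$ is a morphism. Source and target are semistable, and the target has smaller slope because $\deg L>2g-2$. Hence $w=0$.
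\end{proof}

Let $\cZ^{ss}\subset\cZ$ be the set of semistable points, and let $q:\cZ^{ss}\to\M$ be the classifying map. We recall the standard comparison between the two descriptions of the moduli problem.

\begin{proposition}\label{q}
The map $q$ is continuous. It sends every neighborhood of a polystable point $x$ onto a neighborhood of $q(x)$.
\end{proposition}

\begin{proof}
For $n\gg0$ the spaces $H^0(E(n))$ form a vector bundle over $\cZ^{ss}$. Local frames give continuous local lifts of $q$ to $Q$, so $q$ is continuous. Conversely, let $\tilde x\in Q$ represent $x$. A smooth trivialization of the universal bundle in the $Q$-direction gives a continuous map from a neighborhood of $\tilde x$ to $\cZ^{ss}$, over $\M$. Composing with a fixed complex gauge transformation, we may assume that it sends $\tilde x$ to $x$. It remains to recall that a good quotient is open in the classical topology at each point of a closed orbit \cite{Lun,Nee}.
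\end{proof}

\subsection{Harmonic Metrics}

Put
$$N=\|\varphi\|^2,\qquad m=|\lambda|^2|s|^2,\qquad \zeta=(s^*\varphi)^*\in\Omega^{0,1}(\End\E).$$
Consider the closed form $\Omega=i\partial\db(\|a\|^2+N)$ on $\cC$, and let $H$ be the associated Hermitian form. By \eqref{phi}, along the complex line with direction $(\alpha,\psi,\tau)$ we have
$$\varphi(\epsilon)=\varphi+\epsilon\psi+\bar\epsilon\lambda s(\alpha^*)+|\epsilon|^2\tau s(\alpha^*).$$
Therefore
\begin{equation}\label{H}
H(v,v')=\langle(1+m)\alpha,\alpha'\rangle+\langle\psi,\psi'\rangle+\langle\tau\zeta,\alpha'\rangle+\langle\alpha,\tau'\zeta\rangle .
\end{equation}
This form is $\cG$-invariant and positive definite on vertical vectors. We write $\|\cdot\|_H$ for the resulting norm on vertical vectors, and we use it to define $d_0^*$ and $d_1^*$.

Define a Hermitian endomorphism $\mu(x)$ by requiring that, for all Hermitian $u$,
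\begin{equation}\label{mu}
\begin{aligned}
\langle\mu,u\rangle&=\langle\F-2\pi\nu,u\rangle+\tfrac12\,dN(u^\sharp)\\
&=\langle\F-2\pi\nu+[\varphi,\varphi^*],u\rangle-2\Re\langle\lambda s\partial_Au,\varphi\rangle .
\end{aligned}
\end{equation}
On $\cZ$, equations \eqref{kahler} and \eqref{hol} give $\partial_A^*(s^*\varphi)=-\lambda|s|^2\F+\kappa\varphi$. Here $\kappa$ is a smooth section of $L^{-1}$ that depends only on $s$ and the fixed metrics. Thus on $\cZ$
\begin{equation}\label{mu2}
\mu=(1+2m)\F-2\pi\nu+[\varphi,\varphi^*]-\bar\lambda\kappa\varphi-(\bar\lambda\kappa\varphi)^* .
\end{equation}

\begin{definition}
Let $\cN=\{x\in\cZ:\mu(x)=0\}$, and let $\cN_\lambda$ be its fiber over $\lambda$. A smooth metric $h$ on a twisted $\lambda$-connection $(E,\nabla)$ is \emph{harmonic} if its Chern connection and $\varphi_h=\nabla-\lambda s\partial_h$ satisfy $\mu=0$. We then call $(E,\nabla,h)$ a \emph{harmonic object}.
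\end{definition}

The next proposition says that $\mu$ and $N$ are moment maps for $\Omega$, including in the $\lambda$-direction. Let $R=(0,\varphi,\lambda)$ be the generator of the $\C^*$-action. It is tangent to $\cZ$.

\begin{proposition}\label{moment}
For every tangent vector $v$ to $\cC$ and every Hermitian $u$,
$$\langle d\mu(v),u\rangle=2\Re H(v,u^\sharp),\qquad dN(v)=2\Re H(v,R).$$
\end{proposition}

\begin{proof}
By \eqref{kahler}, $\langle d\F(v),u\rangle=-2\Re\langle\alpha,\db_Au\rangle$, as in \cite{AB}. This accounts for the term $\langle\alpha,\alpha'\rangle$ of $H$. The rest of $H$ is the Levi form $H_N$ of $N$. Since $N$ is $\cG$-invariant, the function $f=\partial N(u^\sharp)$ is real and equals $\frac12dN(u^\sharp)$. Since $u^\sharp$ is holomorphic, $\db f(v)=H_N(u^\sharp,v)$. Hence $df(v)=2\Re H_N(v,u^\sharp)$, which proves the first formula. Both sides of the second formula equal $2\Re\langle\psi+\lambda s(\alpha^*),\varphi\rangle$.
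\end{proof}

\begin{proposition}\label{basic}
Fix $\lambda$.
\begin{enumerate}
\item Harmonic objects are closed under tensor products, duals, and direct sums of objects of equal slope.
\item Harmonic objects are polystable.
\item A morphism of twisted $\lambda$-connections between harmonic objects of equal slope intertwines the Chern connections, the fields $\varphi$ and the fields $\varphi^*$. In particular, isomorphic harmonic objects are unitarily isomorphic.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Every term of \eqref{mu2} is compatible with these operations.

(2) Let $E'$ be an invariant subbundle with orthogonal projection $p$. Let $\gamma$ and $\chi$ be the components of $\db_A$ and $\varphi$ in $\Hom(E'^\perp,E')$. By invariance, the component of $\varphi$ in $\Hom(E',E'^\perp)$ is $\lambda s(\gamma^*)$. We also have $\partial_Ap=-\gamma^*$ and the Chern--Weil formula $\langle\F,p\rangle=2\pi\deg E'+\|\gamma\|^2$. Substituting in \eqref{mu} gives
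$$0=\langle\mu,p\rangle=2\pi(\deg E'-\nu\rank E')+\int_X\big((1+m)|\gamma|^2+|\chi|^2\big)\omega .$$
So $E'$ has slope at most $\nu$, and in the case of equality the object splits orthogonally into harmonic objects. Induction on the rank finishes the proof.

(3) Put $\nabla''=\bar\lambda\bar s\db_A-\varphi^*$, an operator from $\E$ to $\E\otimes\bar L$. For a section $e$, we expand the squares and use \eqref{kahler} and \eqref{mu} with $u=e\otimes e^*$. This gives
$$\int_X\Big((1+m)\big(|\partial_Ae|^2-|\db_Ae|^2\big)+|\nabla''e|^2-|\nabla e|^2\Big)\omega=\langle(\mu+2\pi\nu)e,e\rangle .$$
Apply this to the harmonic object $\Hom(E_1,E_2)$, which has slope zero. If $\db_Ae=\nabla e=0$, then $\partial_Ae=\nabla''e=0$, and hence $\varphi e=\varphi^*e=0$. The last assertion follows by polar decomposition.
\end{proof}

\subsection{Example}

For $\lambda=0$, the equation $\mu=0$ is the twisted Hitchin equation of Theorem \ref{known}(3). The definition also makes sense in the case $L=K$, $s=\mathrm{id}$, $\nu=0$, which we otherwise exclude. If $K$ has the metric induced by $\omega$, then $\kappa=0$ and the equation becomes
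$$(1+2|\lambda|^2)\F+[\varphi,\varphi^*]=0 .$$
This is Mochizuki's equation \cite{Moc} for the rescaled operator $(1+|\lambda|^2)^{-1/2}\nabla$.

\section{Kobayashi--Hitchin Correspondence for Twisted $\lambda$-Connections}\label{sec3}

We use a continuity method along the $\C^*$-orbits, starting from $\lambda=0$. Closedness comes from the following lemma.

\begin{lemma}\label{cpt}
Every point of $\cN$ is $\cG$-equivalent to a smooth one. A sequence in $\cN$ on which $\lambda$ and $N$ are bounded has a subsequence that converges in $C^\infty$ modulo $\cG$.
\end{lemma}

\begin{proof}
Applying \eqref{kahler} to $\End\E\otimes L$ gives
$$\|\partial_A\varphi\|^2=\|\db_A\varphi\|^2+\langle\F,[\varphi,\varphi^*]\rangle+\langle i\Lambda_\omega F_L\,\varphi,\varphi\rangle .$$
By \eqref{hol}, $|\db_A\varphi|^2=m|\F|^2$. Eliminating $[\varphi,\varphi^*]$ with \eqref{mu2}, we get
$$\|\partial_A\varphi\|^2+\int_X(1+m)|\F|^2\omega\leq C(1+\|\F\|),$$
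where $C$ depends only on the fixed data and on the bounds for $\lambda$ and $N$. So $\F$, $\partial_A\varphi$ and $\db_A\varphi$ are bounded in $L^2$. By the inequalities of Kato and Sobolev, $\varphi$ is bounded in $L^p$ for all $p<\infty$. By \eqref{mu2}, so is $\F$.

Uhlenbeck's theorem \cite{Uhl} now gives Coulomb gauges on a fixed finite cover of $X$, in which $A$ is bounded in $L^p_1$, with $p>2$. Equation \eqref{mu2} expresses $\F$ as a polynomial in $\varphi$ and $\varphi^*$. If $A$ is bounded in $L^p_j$ and $\F$ in $L^p_{j-1}$, then on smaller sets \eqref{hol} bounds $\varphi$ in $L^p_j$. This bounds $\F$ in $L^p_j$, and hence $A$ in $L^p_{j+1}$. All derivatives are therefore bounded, and the usual patching of local gauges gives both assertions.
\end{proof}

In particular, Propositions \ref{basic} and \ref{smooth} show that $\cZ$ is a manifold near $\cN$.

Openness has to be proved at reducible solutions as well. We use the \L ojasiewicz inequality, following Duistermaat's argument for moment maps in finite dimensions \cite{Ler}.

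\begin{lemma}\label{local}
Let $x\in\cN$, and let $U$ be a neighborhood of $x$ in $\cZ$. Then for every $y\in\cZ$ close enough to $x$, the closure of $\cG^\C y$ meets $\cN\cap U$.
\end{lemma}

\begin{proof}
\textbf{Step 1: Reduction to small eigenvalues.}
Let $\mathcal H_j$ be the space of Hermitian endomorphisms of class $L^2_j$. Define $\Delta_y:\mathcal H_{k+1}\to\mathcal H_{k-1}$ by $\Delta_yu=d\mu_y(u^\sharp)$. By Proposition \ref{moment},
$$\langle\Delta_yu,u'\rangle=2\Re H(u^\sharp,u'^\sharp).$$
So $\Delta_y$ is elliptic, self-adjoint and nonnegative. Fix $\delta>0$ below the first positive eigenvalue of $\Delta_x$, and let $p_y$ be the spectral projection of $\Delta_y$ for $[0,\delta)$. On a $\cG$-invariant neighborhood of $x$, the operator $p_y:\mathcal H_{k-1}\to\mathcal H_{k+1}$ has constant finite rank and is real analytic in $y$. In this neighborhood consider the $\cG$-invariant set
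$$\cY=\{y\in\cZ:\ p_y\mu(y)=\mu(y)\}.$$

Near $x$, the set $\cY$ is the zero set of $y\mapsto(1-p_x)(1-p_y)\mu(y)$. For $u\in\ker p_x$, the derivative of this map at $x$ sends $u^\sharp$ to $\Delta_xu$, and $\Delta_x$ is invertible on $\ker p_x$. By the implicit function theorem, $\cY$ is a real analytic submanifold near $x$. Moreover, each $y\in\cZ$ near $x$ is moved into $\cY$ by some $e^u$, with $u\to0$ as $y\to x$. It therefore suffices to treat $y\in\cY$. On $\cY$ we have $\mu\in\mathcal H_{k+1}$, so $\mu^\sharp$ is defined.

\textbf{Step 2: Two estimates.}
Let $f=\|\mu\|^2$. We claim that there are $C>0$ and $\vartheta\in[\frac12,1)$ such that, on $\cY$ near $x$,
\begin{equation}\label{est}
\|\mu^\sharp\|_{L^2_k}\leq C\|\mu^\sharp\|_H,\qquad f^\vartheta\leq C\|\mu^\sharp\|_H .
\end{equation}

Equivariance of $\mu$ gives $d\mu((i\mu)^\sharp)=[i\mu,\mu]=0$. So $\Im H(\mu^\sharp,u^\sharp)=0$ for all Hermitian $u$, which means that $2d_0^*d_0\mu=\Delta_y\mu$. This element lies in the image of $p_y$, where the relevant Sobolev norms are uniformly equivalent. It also satisfies
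$$\|\Delta_y\mu\|^2\leq\delta\langle\Delta_y\mu,\mu\rangle=2\delta\|\mu^\sharp\|_H^2 .$$
Since $d_1d_0\mu=0$, the elliptic estimate for $d_0^*\oplus d_1$ proves the first inequality.

The image of $d_0$ has finite codimension in $T_x\cZ$. Hence the tangent space of $\cG x$ has finite codimension in $T_x\cY$. Choose a finite-dimensional analytic submanifold $S\subset\cY$ through $x$ that is transverse to this orbit. Then $\cG S$ contains a neighborhood of $x$ in $\cY$, and this remains true if $S$ is shrunk. The \L ojasiewicz inequality on $S$ gives $f^\vartheta\leq C|d(f|_S)|$ near $x$. Since $df(v)=4\Re H(v,\mu^\sharp)$, the second inequality holds on $S$. Both of its sides are $\cG$-invariant, so it holds on $\cY$ near $x$.

\textbf{Step 3: A flow of finite length.}
We look for a vector field on $\cY$ of the form $W=(\eta-\mu)^\sharp$, with $\eta\in\mathcal H_{k+1}\cap\ker p_y$. Tangency to $\cY$ means $(1-p_y)d\mu(W)=dp(W)\mu$, that is,
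$$\Delta_y\eta-dp(\eta^\sharp)\mu=-dp(\mu^\sharp)\mu .$$
All terms lie in $\ker p_y$, because $p\,(dp)\,p=0$. Near $x$ the left side is a small perturbation of an invertible operator. So there is a unique solution $\eta$, depending smoothly on $y$, and $\|\eta\|_{L^2_{k+1}}\leq C\|\mu^\sharp\|_{L^2_k}$. We obtain
$$df(W)=2\langle\Delta_y(\eta-\mu),\mu\rangle=-4\|\mu^\sharp\|_H^2,\qquad \|W\|_{L^2_k}\leq C\|\mu^\sharp\|_H .$$
Along a trajectory of $W$ on which $f>0$, \eqref{est} then gives
$$-\frac{d}{dt}f^{1-\vartheta}\geq C^{-1}\|W\|_{L^2_k},\qquad \frac{df}{dt}\leq-C^{-1}f^{2\vartheta}.$$
Thus the trajectory starting at $y$ has length at most $Cf(y)^{1-\vartheta}$. If $y$ is close enough to $x$, the trajectory exists for all $t\geq0$ and converges to a point of $U$ at which $f=0$. At finite times it lies in $\cG^\C y$, as one sees by integrating $\dot gg^{-1}=\eta-\mu$.
\end{proof}

\begin{lemma}\label{scale}
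Let $0<t<t'$, and let $h$ and $h'$ be harmonic metrics for $(E,t\nabla)$ and $(E,t'\nabla)$ respectively. Put $n(h)=\|\nabla-\lambda s\partial_h\|_h^2$. Then $n(h')\leq n(h)$.
\end{lemma}

\begin{proof}
Let $\mathcal D$ be Donaldson's functional \cite{Don1} on the metrics of $E$, normalized by
$$\delta\mathcal D=\int_X\Tr\big(h^{-1}\delta h\,(\F_h-2\pi\nu)\big)\omega .$$
Consider $\mathcal D+t^2n$ along a path $h(e^{\epsilon u}\cdot,e^{\epsilon u}\cdot)$ with $u$ Hermitian. By \eqref{mu} its first derivative is $2\langle\mu,u\rangle$, where $\mu$ is computed for $t\nabla$. By Proposition \ref{moment} its second derivative is $4\|u^\sharp\|_H^2\geq0$. So $h$ minimizes $\mathcal D+t^2n$, and likewise $h'$ minimizes $\mathcal D+t'^2n$. Adding the two resulting inequalities gives $(t'^2-t^2)(n(h')-n(h))\leq0$.
\end{proof}

These three lemmas give the main result of the section.

\begin{theorem}\label{KH}
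A twisted $\lambda$-connection admits a harmonic metric if and only if it is polystable. The map $q$ induces a homeomorphism $\cN/\cG\to\M$.
\end{theorem}

\begin{proof}
By Propositions \ref{q} and \ref{basic}, the map $\cN/\cG\to\M$ is well defined, continuous and injective.

It is also open. Let $U$ be a neighborhood of $x\in\cN$. By Proposition \ref{q}, every $p\in\M$ near $q(x)$ equals $q(y)$ for some semistable $y$ near $x$. Lemma \ref{local} gives a point $y'\in\cN\cap U$ in the closure of $\cG^\C y$, and $q(y')=p$ by continuity.

Thus the map is a homeomorphism onto an open set $\M'\subset\M$. By Theorem \ref{known}(3), $\M'$ contains $\M_0$. Now let $p\in\M$. By Theorem \ref{known}(2), $t\cdot p\in\M'$ for all small $t>0$. Suppose that $t\cdot p=q(x_t)$ with $x_t\in\cN$ for $0<t<t_1$. By Lemma \ref{scale}, $N(x_t)/t^2$ is nonincreasing, so $N(x_t)$ stays bounded as $t\to t_1$. By Lemma \ref{cpt}, a subsequence converges modulo $\cG$ to some $x\in\cN$, and $q(x)=t_1\cdot p$. Since $\M'$ is open, it follows that $t\cdot p\in\M'$ for all $t>0$. Hence $\M'=\M$.
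\end{proof}

\section{Non-abelian Hodge Correspondence}\label{sec4}

\subsection{Construction}

Consider the open part of $\cZ$ on which $d_1$ is surjective. It contains $\cN$. On it, let $V=(\alpha,\psi,1)$ be the unique tangent vector with $\tau=1$ that is $H$-orthogonal to all vertical tangent vectors of $\cZ$. By \eqref{lin} and \eqref{H}, $V$ is characterized by
\begin{equation}\label{V}
d_1(\alpha,\psi)=-s(F_A),\qquad \Big(\alpha+\frac{\zeta}{1+m},\ \psi\Big)\in\operatorname{im}d_1^* .
\end{equation}
Explicitly, with $v_0=(-\zeta/(1+m),0)$,
$$(\alpha,\psi)=v_0-d_1^*(d_1d_1^*)^{-1}\big(d_1v_0+s(F_A)\big).$$
The operator $d_1d_1^*:L^2_{k+1}\to L^2_{k-1}$ is invertible, so no derivative is lost. Thus $V$ is a smooth $\cG$-invariant vector field on a Hilbert manifold, and it has a local flow.

\begin{lemma}\label{mono}
The flow of $V$ preserves $\cN$. Put $c=\max_X|s|^2$. Along a trajectory with $\lambda>0$, the function $e^{c\lambda^2}N$ is nondecreasing and the function $\lambda^{-2}N$ is nonincreasing.
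\end{lemma}

\begin{proof}
The vectors $u^\sharp$ are vertical and tangent to $\cZ$. So $d\mu(V)=0$ by Proposition \ref{moment}, which proves the first assertion.

The vector $R-\lambda V$ is also vertical and tangent to $\cZ$, so it is orthogonal to $V$. For real $\lambda$ this gives
$$\frac{dN}{d\lambda}=2\Re H(V,R)=2\lambda H(V,V),$$
and also
$$N=H(R,R)=\lambda^2H(V,V)+\|R-\lambda V\|_H^2\geq\lambda^2H(V,V).$$
On the other hand, \eqref{H} gives
$$H(V,V)\geq\|\alpha\|^2-2\|\alpha\|\,\|\zeta\|\geq-\|\zeta\|^2\geq-cN .$$
Therefore $-2c\lambda N\leq dN/d\lambda\leq2N/\lambda$.
\end{proof}

\begin{proposition}\label{flow}
For every $\lambda\in\C$, the time-one map of the vector field $\lambda V$ is a $\cG$-equivariant homeomorphism $\Phi_\lambda:\cN_0\to\cN_\lambda$. It induces a bijection between the sets of smooth triples. The map $(x,\lambda)\mapsto\Phi_\lambda(x)$ is a homeomorphism $\cN_0\times\C\to\cN$.
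\end{proposition}

\begin{proof}
The rotations $(A,\varphi,\lambda)\mapsto(A,e^{i\theta}\varphi,e^{i\theta}\lambda)$ are holomorphic and preserve $\cZ$, $H$ and $\mu$. So it is enough to show that each trajectory of $V$ in $\cN$ over $[0,\infty)$ extends to that whole interval.

By Lemma \ref{mono}, $N$ stays bounded as $\lambda$ decreases to any value in $[0,\infty)$. In the forward direction the trajectory immediately reaches $\lambda>0$, and from then on $N=O(\lambda^2)$. By Lemma \ref{cpt}, over a bounded interval the trajectory stays in a set that is compact modulo $\cG$. Since $V$ is $\cG$-invariant, the local existence time is bounded below on such a set. This proves the extension.

Continuity of $\Phi$ and of its inverse is the continuous dependence of solutions of an ordinary differential equation on the data. The formula for $V$ does not depend on $k$, and the argument applies to every $k$. Hence smooth triples remain smooth in both directions.
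\end{proof}

\subsection{Categorical Version}

\begin{lemma}\label{tensor}
The maps $\Phi_\lambda$ commute with tensor products, duals, and direct sums of objects of equal slope. They send the unit object to the unit object.
\end{lemma}

\begin{proof}
Let $x_1$ and $x_2$ be harmonic objects with the same $\lambda$. Consider the bundle map
$$\iota:\End\E_1\oplus\End\E_2\to\End(\E_1\otimes\E_2),\qquad \iota(u_1,u_2)=u_1\otimes1+1\otimes u_2 .$$
It is parallel, preserves brackets and commutes with $*$. It sends the pairs $(F_{A_j})$, $(\varphi_j)$ and $(\zeta_j)$ to the corresponding fields of $x_1\otimes x_2$.

The operators $d_1$ and $d_1^*$ are built from covariant derivatives, from $\operatorname{ad}\varphi$ and $\operatorname{ad}\varphi^*$, and from coefficients that do not depend on the bundle. Hence both operators commute with $\iota$. It follows that $\iota$ sends the solutions of \eqref{V} at $x_1$ and $x_2$ to a solution of \eqref{V} at $x_1\otimes x_2$. This point is harmonic, so $V$ is defined there and equals that solution.

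Thus the tensor product of two trajectories is a trajectory, and
$$\Phi_\lambda(x_1\otimes x_2)=\Phi_\lambda(x_1)\otimes\Phi_\lambda(x_2)$$
for harmonic Higgs bundles $x_1,x_2$. For direct sums and duals, replace $\iota$ by the block diagonal inclusion and by $u\mapsto-u^{\mathsf T}$. For the unit object we have $F_A=0$ and $\varphi=0$, so $V=(0,0,1)$.
\end{proof}

\begin{lemma}\label{morph}
Let $x_1,x_2$ be harmonic Higgs bundles of equal slope. A smooth bundle map $\E_1\to\E_2$ is a morphism $x_1\to x_2$ if and only if it is a morphism $\Phi_\lambda(x_1)\to\Phi_\lambda(x_2)$.
\end{lemma}

\begin{proof}
By Proposition \ref{basic}(3), the endomorphisms of a harmonic object $x$ form a finite-dimensional $C^*$-algebra. This algebra is spanned by its unitary elements, which form the stabilizer of $x$ in $\cG$. An equivariant bijection preserves stabilizers. So $x$ and $\Phi_\lambda(x)$ have the same endomorphisms. Apply this to $x=x_1\oplus x_2$ and use Lemma \ref{tensor}.
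\end{proof}

\begin{theorem}[\textbf{Non-abelian Hodge Correspondence}, Categorical version]\label{cat}
For all $\lambda$ and $\nu$, the transport $\Phi_\lambda$ defines a $\C$-linear equivalence $\cP_0^\nu\simeq\cP_\lambda^\nu$. These equivalences preserve direct sums, tensor products, duals and underlying smooth bundles.
\end{theorem}

\begin{proof}
Consider the category of harmonic objects of slope $\nu$, with all morphisms of twisted $\lambda$-connections as arrows. By Theorem \ref{KH}, forgetting the metric is an equivalence from this category to $\cP^\nu_\lambda$. By Proposition \ref{basic}(1), this equivalence respects the tensor operations.

On harmonic objects, apply $\Phi_\lambda$ to objects and the identity to bundle maps. By Proposition \ref{flow} and Lemma \ref{morph}, this is an isomorphism of categories. By Lemma \ref{tensor}, it commutes strictly with the tensor operations. It preserves the associativity and commutativity constraints, since these are fixed maps of smooth bundles.
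\end{proof}

The equivalence commutes with taking the fiber at a point of $X$. This gives the following consequence.

\begin{corollary}
The Tannakian categories $\cP^0_0$ and $\cP^0_\lambda$ have isomorphic pro-reductive fundamental groups. Corresponding objects have the same Tannakian monodromy group.
\end{corollary}

\subsection{Moduli Version}

Let $M_\lambda\subset\M_\lambda$ be the stable locus. At a stable point the automorphisms are scalars and $d_1$ is surjective. So $M_\lambda$ is smooth, with tangent space $\ker d_1/\operatorname{im}d_0$.

At a stable $x\in\cN_\lambda$, the operator $\Delta_x$ maps onto the Hermitian endomorphisms whose trace has integral zero, and $\mu$ takes its values in that space. Hence the stable part of $\cN_\lambda$ is a manifold, on which $\cG/U(1)$ acts freely. The tangent space of the quotient is $\ker d_1\cap\ker d_0^*$, and $q$ identifies the quotient diffeomorphically with $M_\lambda$. By K\"ahler reduction, $\Omega$ descends to a K\"ahler form $\Omega_\lambda$ on $M_\lambda$. The form $\Omega_0$ is the usual $L^2$ K\"ahler form on the moduli space of twisted Higgs bundles.

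\begin{theorem}[\textbf{Non-abelian Hodge Correspondence}, Moduli version]\label{mod}
In every rank and degree, the equivalences of Theorem \ref{cat} induce a homeomorphism
$$\M_0\times\C\simeq\M$$
over $\C$. For each $\lambda$ it restricts to a symplectomorphism $(M_0,\Omega_0)\simeq(M_\lambda,\Omega_\lambda)$.
\end{theorem}

\begin{proof}
The first assertion follows from Proposition \ref{flow} and Theorem \ref{KH}. A polystable object is stable exactly when all its endomorphisms are scalars. So Lemma \ref{morph} shows that the stable loci correspond. On them the map is a diffeomorphism, because it is induced by a smooth flow.

By the definition of $V$, the contraction of $\Omega$ with any constant multiple of $V$ restricts to zero on each fiber of $\cZ\to\C$. Since $\Omega$ is closed, Cartan's formula shows that the flow preserves the restrictions of $\Omega$ to the fibers. It therefore preserves the reduced forms.
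\end{proof}

Taking $L=K(D)$ and $\lambda=1$, we obtain $\M_{\rm Dol}(X,D,r,d)\simeq\M_{\rm dR}(X,D,r,d)$.

\section{Deformation of the Curve and Confluence of Poles}\label{sec5}

The bundle $LK^{-1}$ need not have a nonzero section. We now remove this restriction by letting $(X,L)$ vary. In the next theorem $\lambda=0$, and we may take $s=0$.

\begin{theorem}\label{def}
Let $X$ and $X'$ have genus $g$, and let $L$ and $L'$ be line bundles on them with $\deg L=\deg L'>2g-2$. Then there is an equivalence, slope by slope, between polystable $L$-twisted Higgs bundles on $X$ and polystable $L'$-twisted Higgs bundles on $X'$. It preserves direct sums, tensor products and duals. It induces homeomorphisms of the moduli spaces, which are symplectomorphisms on the stable loci.
\end{theorem}

\begin{proof}
Identify the underlying surfaces by an area-preserving diffeomorphism, and identify the underlying Hermitian line bundles. Join the two pairs by a smooth path $(j_t,B_t)$, $0\leq t\leq1$, of complex structures on the surface and unitary connections on the line bundle. Let $\Pi_t$ be the projection onto $(0,1)$-forms for $j_t$, and put
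$$\mathcal E_t(A,\varphi)=\Pi_t\,d_{A\otimes B_t}\varphi .$$
The Higgs bundles at time $t$ form the zero set of $\mathcal E_t$. The functions $\mu=\F-2\pi\nu+[\varphi,\varphi^*]$ and $N$, and the form $\Omega$, do not depend on $t$.

Since $\Pi_t\mathcal E_t=\mathcal E_t$, the form $\partial_t\mathcal E_t$ has type $(0,1)$ on the zero set. Wherever $d_1$ is surjective, consider the equation
$$\dot A=\alpha-\alpha^*,\quad\dot\varphi=\psi,\qquad(\alpha,\psi)=-d_1^*(d_1d_1^*)^{-1}\partial_t\mathcal E_t ,$$
with all operators taken at time $t$. The right side is of class $L^2_k$, and the equation defines a smooth vector field on the manifold $\{(t,A,\varphi):\mathcal E_t=0\}$. The vector $(\alpha,\psi)$ is orthogonal to $\ker d_1$, which contains $(0,\varphi)$ and all $d_0u$. By Proposition \ref{moment}, $\mu$ and $N$ are constant along trajectories.

The estimates of Lemma \ref{cpt} are uniform in $t$. Hence the trajectories with $\mu=0$ exist on all of $[0,1]$, in both directions. They define a $\cG$-equivariant homeomorphism between the solution spaces at $t=0$ and $t=1$.

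Finally, $\partial_t\mathcal E_t$ is linear in $\varphi$ and its covariant derivative, with coefficients that do not depend on the bundle. So it is compatible with the maps used in Lemma \ref{tensor}. The proofs of Lemmas \ref{tensor} and \ref{morph} and of Theorems \ref{cat} and \ref{mod} now apply without change.
\end{proof}

\begin{corollary}\label{confl}
Let $X$ and $X'$ have genus $g$, and let $D$ and $D'$ be effective divisors on them of the same degree $n\geq1$. In each of the following cases the polystable objects form equivalent tensor categories, and the equivalence induces homeomorphisms of the moduli spaces in all ranks and degrees:
\begin{enumerate}
\item $L$-twisted Higgs bundles on $X$, for any $L$ of degree $2g-2+n$, and connections on $X$ with poles bounded by $D$;
\item connections on $X$ with poles bounded by $D$, and connections on $X'$ with poles bounded by $D'$.
\end{enumerate}
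In particular, for distinct points $p_1,\dots,p_n\in X$ and any $p\in X$,
$$\M_{\rm dR}(X,p_1+\cdots+p_n,r,d)\simeq\M_{\rm dR}(X,np,r,d).$$
\end{corollary}

\begin{proof}
For (1), apply Theorem \ref{def} to $L$ and $K(D)$, and then Theorems \ref{cat} and \ref{mod} with $\lambda=1$. For (2), pass to Higgs bundles on both sides and apply Theorem \ref{def} to $K_X(D)$ and $K_{X'}(D')$.
\end{proof}

\end{document}
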